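\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem*{induction}{Induction statement}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\title{Carleson's Theorem in Every UMD Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Fourier series of a function in $L^p(\T;X)$, $p>1$, converges almost everywhere whenever $X$ is a UMD space. This answers a question of Rubio de Francia from 1986. We also prove the polynomial Carleson theorem and a variational Carleson theorem in every UMD space. The main step counts large time-frequency coefficients by uniform convexity, in place of Bessel's inequality.

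Finally, we show that the square function for arbitrary intervals behaves differently. Its vector-valued $L^2$ estimate characterizes Hilbert spaces, and the $L^2(w)$ estimate conjectured by Rubio de Francia for $A_1$ weights is false.
\end{abstract}

\maketitle

\section{Introduction}

A Banach space $X$ is called a UMD space if martingale differences are unconditional in $L^2(X)$. By theorems of Burkholder \cite{Bur} and Bourgain \cite{Bou83}, these are exactly the spaces for which the Hilbert transform is bounded on $L^p(\R;X)$, $1<p<\infty$; see \cite{LvN} for the sharp relations between the constants. Figiel \cite{Fig} showed that every Calder\'on--Zygmund operator then extends to $L^p(\R^n;X)$.

For the operators of time-frequency analysis, vector-valued estimates have required more structure. The helicoidal method of Benea and Muscalu \cite{BM}, for example, treats the bilinear Hilbert transform and the Carleson operator with values in iterated Lebesgue spaces. It removes one space at a time, until only a localized scalar estimate is left. In an abstract Banach space there is no such reduction. In this paper we show that, for the Carleson operator, the UMD property alone is enough.

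All Banach spaces below are complex. Let $S_Nf$ be the $N$th partial sum of the Fourier series of $f$ on $\T=\R/\mathbb Z$. The inequality in question is
\begin{equation}\label{eq:CH}
\Big\|\sup_N\|S_Nf\|_X\Big\|_{L^p(\T)}\le C\|f\|_{L^p(\T;X)}.
\end{equation}
For $X=\mathbb C$ and $1<p<\infty$, it is the theorem of Carleson \cite{Car} and Hunt \cite{Hunt}. Rubio de Francia \cite{RF86} extended it to UMD lattices. The most general result so far is the following.

\begin{theorem}[Hyt\"onen, Lacey \cite{HL}]
Inequality \eqref{eq:CH} holds for $1<p<\infty$ if $X=[X_0,H]_\vartheta$, $0<\vartheta<1$, is a complex interpolation space between a UMD space $X_0$ and a Hilbert space $H$.
\end{theorem}

The Hilbert space supplies the orthogonality of wave packets, and a part of it survives the interpolation. For a general UMD space, Parcet, Soria and Xu \cite{PSoX} obtained the growth bound $\|S_Nf(x)\|=o(\log\log N)$. This left open the problem raised in \cite{RF86}:

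\begin{question}\label{Q1}
Does Carleson's theorem hold in every UMD space?
\end{question}

Two stronger forms of the scalar theorem are known. To state the first, let $X,Y$ be Banach spaces. A \emph{Calder\'on--Zygmund operator} is a bounded operator $T:L^2(\R^n;X)\to L^2(\R^n;Y)$ which is given, away from the support of its argument, by a kernel $\cK(x,y)\in\mathcal L(X,Y)$. The kernel satisfies $\|\cK(x,y)\|\le C|x-y|^{-n}$ and, for some $0<\theta\le1$,
\[
\|\cK(x,y)-\cK(x,y')\|+\|\cK(y,x)-\cK(y',x)\|\le C\frac{|y-y'|^\theta}{|x-y|^{n+\theta}}\quad\text{if }2|y-y'|\le|x-y|.
\]
For $d\ge1$, the associated \emph{polynomial Carleson operator} is
\[
\mathcal C_df(x)=\sup_{\deg Q\le d}\ \sup_{0<\varepsilon<R}\Big\|\int_{\varepsilon<|x-y|<R}\cK(x,y)e^{iQ(y)}f(y)\,dy\Big\|_Y,
\]
where $Q$ runs over real polynomials. In the scalar case it is bounded on $L^p$, $1<p<\infty$, by the work of Lie \cite{Lie} and Zorin-Kranich \cite{ZK}.

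For the second, let $S_{[\xi,\eta]}$ be the convolution on $\R$ with $(e^{i\eta t}-e^{i\xi t})/(2\pi it)$. The \emph{variational Carleson operator} is
\[
\mathcal V_rf(x)=\sup_{N}\sup_{\xi_0<\dots<\xi_N}\Big(\sum_{j=1}^N\|S_{[\xi_{j-1},\xi_j]}f(x)\|^r\Big)^{1/r}.
\]
Oberlin, Seeger, Tao, Thiele and Wright \cite{OSTTW} proved its scalar $L^p$ bounds for $r>\max(2,p')$. Amenta and Uraltsev \cite{AU} obtained vector-valued bounds, again for interpolation spaces.

\begin{question}\label{Q2}
Do the polynomial and the variational Carleson theorems hold in every UMD space?
\end{question}

Closely related to $\mathcal V_r$ is the square function $RF(f)=(\sum_I|S_If|^2)^{1/2}$ of a family of disjoint frequency intervals. Rubio de Francia \cite{RF85} proved that it is bounded on $L^p$ for $2\le p<\infty$, and on $L^p(w)$ for $p>2$ and $w\in A_{p/2}$. He conjectured the weighted bound at $p=2$; see \cite{DFPR} for partial results. A space $X$ has the property $\mathrm{LPR}_p$, $2\le p<\infty$, if
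\[
\E\Big\|\sum_I\epsilon_IS_If\Big\|_{L^p(\T;X)}^p\le C\|f\|_{L^p(\T;X)}^p
\]
for all finite families of disjoint intervals of integers, with independent random signs $\epsilon_I$. Hyt\"onen, Torrea and Yakubovich \cite{HTY} showed that UMD and type $2$ are necessary, and that they are sufficient for intervals of equal length. Sufficient conditions for lattices, when $p>2$, are given in \cite{PSuX}.

\begin{question}\label{Q3}
Does every UMD space of type $2$ have $\mathrm{LPR}_p$? Is $RF$ bounded on $L^2(w)$ for every $w\in A_1$?
\end{question}

We answer Questions \ref{Q1} and \ref{Q2} affirmatively, and both parts of Question \ref{Q3} negatively.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$. Inequality \eqref{eq:CH} holds if and only if $X$ is a UMD space. In that case $S_Nf(x)\to f(x)$ in $X$, for every $f\in L^p(\T;X)$ and almost every $x$.
\end{theorem}

This follows from a result in which the UMD property plays no role. Recall that a space is super-reflexive if it has an equivalent uniformly convex norm, and that UMD spaces are super-reflexive \cite{HNVW}.

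\begin{theorem}\label{thm:poly}
Let $X$ be super-reflexive, let $Y$ be any Banach space, and let $T$ be a Calder\'on--Zygmund operator from $L^2(\R^n;X)$ to $L^2(\R^n;Y)$. Then, for every $d\ge1$ and $1<p<\infty$,
\[
\|\mathcal C_df\|_p\le C\|f\|_{L^p(\R^n;X)}.
\]
In particular, this holds for every scalar Calder\'on--Zygmund operator and every UMD space $X=Y$.
\end{theorem}

\begin{theorem}\label{thm:var}
For every UMD space $X$ and every $1<p<\infty$, there is an $r<\infty$ such that $\|\mathcal V_rf\|_p\le C\|f\|_{L^p(\R;X)}$.
\end{theorem}

Thus Rubio de Francia's inequality holds in every UMD space, once the square function is replaced by an $\ell^r$ sum with $r$ large. For the square function itself we have the following.

\begin{theorem}\label{thm:RF}
\begin{itemize}
\item[i)] A Banach space has $\mathrm{LPR}_2$ if and only if it is isomorphic to a Hilbert space.
\item[ii)] The space $L^2(\T;\ell^4)$, a UMD lattice of type $2$, has $\mathrm{LPR}_p$ for no $p$.
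\item[iii)] There are a weight $w\in A_1(\R)$ and a family of disjoint intervals for which $RF$ is unbounded on $L^2(w)$.
\end{itemize}
\end{theorem}

\begin{remark}
The UMD property passes from $X$ to $L^s(X)$ for $1<s<\infty$. So Theorems \ref{thm:main}--\ref{thm:var} contain multiple vector-valued inequalities in the sense of \cite{BM}, with an arbitrary UMD space innermost. We make no attempt to optimize the exponent $r$ in Theorem \ref{thm:var}.
\end{remark}

\subsection*{The idea of the proof}
The general scheme is Carleson's \cite{Car}. One sorts the local Fourier coefficients of a bounded function by size, and covers those larger than $\delta$ by trees. On a tree where the coefficients are at most $\delta$, the operator has size $\delta$ in every $L^s$ average. Since $s$ is arbitrary, it suffices to cover by $\delta^{-C}$ trees, for any fixed $C$. We use the kernel decomposition of Fefferman \cite{Fef}, and regions similar to the tents of \cite{DT}.

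In \cite{Car,LT}, the number of trees is controlled by orthogonality. We control it as follows. Each large coefficient starts a dyadic martingale, which we follow towards small scales. Suppose that two such martingales, both of norm about $\delta$, reach a scale at which their frequencies can no longer be distinguished. By uniform convexity, a coefficient larger than $(1+c)\delta$ must appear nearby. Hence, away from the trees already chosen at level $(1+c)\delta$, the martingales never collide, and they can be counted as they enter those trees. Lowering the level by the factor $1+c$ therefore multiplies the count by a constant.

For basic sequences, this use of uniform convexity goes back to Gurarii and James; see \cite{Jam}. On a single interval and for linear phases, the resulting count also follows from Bourgain's Hausdorff--Young theorem \cite{Bou82}. The new point is the count over all scales at once.

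Section \ref{sec:prelim} contains the preliminaries, and Section \ref{sec:count} the counting argument. Theorems \ref{thm:main} and \ref{thm:poly} are proved in Section \ref{sec:carleson}, and Theorem \ref{thm:var} in Section \ref{sec:var}. Section \ref{sec:RF}, which is independent of the others, proves Theorem \ref{thm:RF}.

\section{Some Classical Results and Technical Lemmas}\label{sec:prelim}

\begin{notation}
Cubes are half-open and parallel to the axes. We write $\ell(I)$ for the side length of $I$, and $KI$ for its concentric dilate. The dyadic cube of side $2^k$ containing $x$ is $I_k(x)$. The parent of a dyadic cube $J$ is $\hat J$, so that $\hat J\subseteq3J$. We put
\[
\av g_J=\frac1{|J|}\int_Jg,\qquad \Delta_Jg=\av g_J-\av g_{\hat J},\qquad Mg(x)=\sup_{I\ni x}\av{\|g\|}_I,
\]
where the supremum is over all cubes. Until the end of Section \ref{sec:var}, constants may depend on $X,T,n,d$ and on Lebesgue exponents, but not on the functions.
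\end{notation}

\subsection{Uniform convexity}
By Pisier's theorem \cite{Pis}, a super-reflexive space has an equivalent norm such that, for some $2\le q<\infty$ and $c>0$,
\[
\Big\|\frac{x+y}2\Big\|^q+c\Big\|\frac{x-y}2\Big\|^q\le\frac{\|x\|^q+\|y\|^q}2.
\]
Averaging $\|e^{it}x\|^q$ over $t$, we can take it to be a complex norm. We fix this norm on $X$. For a simple random vector $Z$, take $x=Z$ and $y=\E Z$. Jensen's inequality then gives, with $c_0=2^{1-q}c$,
\begin{equation}\label{eq:convex}
\|\E Z\|^q+c_0\E\|Z-\E Z\|^q\le\E\|Z\|^q.
\end{equation}

\begin{lemma}\label{lem:energy}
Let $I$ be a dyadic cube. Let $\cS$ be a nonempty family of dyadic subcubes of $I$ which contains, with each cube, all its ancestors inside $I$. If $\|\av g_L\|\le\Lambda$ whenever $\hat L\in\cS$, then
\[
c_0\sum_{L:\,\hat L\in\cS}|L|\,\|\Delta_Lg\|^q\le\big(\Lambda^q-\|\av g_I\|^q\big)|I|.
\]
\end{lemma}

\begin{proof}
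We may assume that $\cS$ is finite. For $J\in\cS$, apply \eqref{eq:convex} to the averages of $g$ on the children of $J$, and multiply by $|J|$. The sum over $J$ telescopes. The terms that remain correspond to $I$ and to a partition of $I$ into children of cubes of $\cS$.
\end{proof}

We also use the following identity, for $g$ integrable on a dyadic cube $I$ and $\chi$ uniformly continuous, either scalar or operator-valued:
\begin{equation}\label{eq:haar}
\av{\chi g}_I=\av\chi_I\av g_I+\sum_{J\subsetneq I}\frac{|J|}{|I|}\,\Delta_J\chi\,\Delta_Jg.
\end{equation}
The sum runs over dyadic cubes, one generation at a time. Stopping at a given generation amounts to replacing $\chi$ on the left by its conditional expectation, and these conditional expectations converge uniformly to $\chi$.

\subsection{Phases and tiles}
A \emph{phase} is a real polynomial of degree at most $d$ vanishing at the origin. As in \cite{Lie,ZK}, each cube defines a norm on phases,
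$\|Q\|_I=\sup_{x,y\in I}|Q(x)-Q(y)|$. There is a $\beta=\beta(n,d)\ge1$ such that
\begin{equation}\label{eq:poly}
\sup_I|\nabla Q|\lesssim\frac{\|Q\|_I}{\ell(I)},\qquad \|Q\|_{KI}\le K^\beta\|Q\|_I\quad(K\ge1),\qquad|\av{e^{iQ}}_I|\lesssim\|Q\|_I^{-1/d}.
\end{equation}
It suffices to check these on the unit cube centred at the origin. The first is the equivalence of norms in finite dimension. The second holds because the dilations $Q\mapsto Q(e^t\,\cdot)$ form a one-parameter group of linear maps, whose norms are at most $e^{\beta t}$ for $t\ge0$. The third is van der Corput's lemma, in the form of \cite[Proposition 2.1]{SW}.

\begin{definition}
A \emph{tile} is a pair $P=(I_P,Q_P)$ of a dyadic cube and a phase. For two tiles, $\rho(P,P')$ is the least $K\ge1$ such that
\[
I_P\subseteq KI_{P'}\qquad\text{and}\qquad1+\|Q_P-Q_{P'}\|_{I_P}\le K^\beta.
\]
The set $\{P:\rho(P,P')\le K\}$ is the \emph{tree} with \emph{top} $P'$ and \emph{aperture} $K$.
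\end{definition}

The function $\rho$ is not symmetric. For dyadic cubes $J\subseteq I$ we have
\begin{equation}\label{eq:rho}
\rho\big((J,Q),(I,Q)\big)=1,\qquad\rho\big((I,Q),(J,Q')\big)\le\max\Big(\frac{2\ell(I)}{\ell(J)},\,1+\|Q-Q'\|_I\Big).
\end{equation}
Moreover,
\begin{equation}\label{eq:submult}
\rho(P,P'')\le\rho(P,P')\,\rho(P',P'').
\end{equation}
Indeed, call the two factors $K$ and $K'$. Then $I_P\subseteq KI_{P'}\subseteq KK'I_{P''}$, and by \eqref{eq:poly},
\[
1+\|Q_P-Q_{P''}\|_{I_P}\le K^\beta+K^\beta\|Q_{P'}-Q_{P''}\|_{I_{P'}}\le(KK')^\beta.
\]

\subsection{A large coefficient seen from another phase}
From now on $f:\R^n\to X$ has compact support and $0<\|f\|_\infty\le1$, unless stated otherwise. We put
\[
a(I,Q)=\|\av{fe^{iQ}}_I\|\le1,\qquad\alpha=\tfrac12\min(\theta,1/d).
\]
The next lemma says that a large coefficient at one phase forces a jump in the martingale of any sufficiently distant phase.

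\begin{lemma}\label{lem:jump}
There is a $D_0=D_0(n,d)\ge2$ with the following property. Suppose that $\lambda>0$ and that $P=(I,Q)$ satisfies
\[
a(P)\ge\lambda/2,\qquad a(P')\le2\lambda\,\rho(P,P')^\alpha\quad\text{for all tiles }P'.
\]
If $Q'$ is a phase with $D:=\|Q-Q'\|_I\ge D_0$, then there is a dyadic cube $J\subsetneq I$ such that
\[
\ell(J)\ge D^{-4}\ell(I)\qquad\text{and}\qquad\|\Delta_J(fe^{iQ'})\|\ge\lambda/D.
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:haar} with $g=fe^{iQ'}$ and $\chi=e^{i(Q-Q')}$. The left side has norm at least $\lambda/2$. By \eqref{eq:poly} and \eqref{eq:rho}, the first term on the right has norm $\lesssim D^{-1/d}\lambda D^\alpha\le\lambda D^{-1/(2d)}$.

If $\ell(J)=2^{-l}\ell(I)$ with $2^l>D^4$, then $|\Delta_J\chi|\lesssim2^{-l}D$ by \eqref{eq:poly}, and $\|\Delta_Jg\|\lesssim\lambda2^{l/2}$ by \eqref{eq:rho}. These generations contribute $O(\lambda/D)$ in total.

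At most $4\log_2D$ generations remain, and always $|\Delta_J\chi|\le2$. If the conclusion failed, they would contribute at most $8\lambda(\log_2D)/D$. For $D_0$ large, the three contributions would add up to less than $\lambda/2$.
\end{proof}

\section{Counting the Large Coefficients}\label{sec:count}

We fix the constants in the following order. Put $D_1=3^\beta D_0$ and $A=2D_1^4$. Then choose $\kappa\in[2^{-\alpha},1)$ so close to $1$ that
\begin{equation}\label{eq:kappa}
\kappa^{-q}-\kappa^q<c_0D_1^{-4n-q}.
\end{equation}
We will construct countable families $\PP_1,\PP_2,\dots$ of tops. Given these, let $\cR_0=\emptyset$ and
\[
\cR_m=\big\{P:\ \rho(P,P^*)\le A^{m-j+1}\text{ for some }1\le j\le m\text{ and }P^*\in\PP_j\big\}.
\]
Thus at each step the old trees are widened by the factor $A$, and new trees are added.

\begin{proposition}\label{prop:count}
There is a constant $B\ge2$, independent of $f$, for which the families can be chosen so that
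\begin{equation}\label{eq:count}
\sum_{P\in\PP_m}|I_P|\le B^m\|f\|_1\qquad(m\ge1)
\end{equation}
and, for all $m\ge0$,
\begin{equation}\label{eq:outside}
a(P')\le2\kappa^m\rho(P,P')^\alpha\qquad\text{for every }P\notin\cR_m\text{ and every tile }P'.
\end{equation}
\end{proposition}

With $\PP_0=\emptyset$, we prove the following statement. Estimate \eqref{eq:outside} will be obtained along the way.

\begin{induction}[$\mathscr P(m)$]
The family $\PP_m$ satisfies \eqref{eq:count}, and $a(P)\le\kappa^m$ for every $P\notin\cR_m$.
\end{induction}

Both $\mathscr P(0)$ and the case $m=0$ of \eqref{eq:outside} follow from $a\le1$. Let $m\ge1$, assume $\mathscr P(0),\dots,\mathscr P(m-1)$, and put $\lambda=\kappa^m$.

\subsection*{Step 1: Selection of the new tops}
Let $\cR'$ be the part of $\cR_m$ which comes from the families $\PP_j$ with $j<m$. Suppose that $P\notin\cR'$ and $\rho(P,P')\le A^l$, where $l\ge1$ is an integer. If $l\le m$, then \eqref{eq:submult} shows that $P'\notin\cR_{m-l}$, and so $a(P')\le\kappa^{m-l}$. For $l>m$ this bound is trivial. Taking $l=1$, and then $l=1+\lfloor\log_2\rho(P,P')\rfloor$, we find that for $P\notin\cR'$
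\begin{align}
a(P')&\le\lambda/\kappa&&\text{if }\rho(P,P')\le A,\label{eq:near}\\
a(P')&\le2\lambda\,\rho(P,P')^\alpha&&\text{for every }P'.\label{eq:far}
\end{align}
Since $\cR'\subseteq\cR_m$, this proves \eqref{eq:outside}.

Call a tile \emph{eligible} if it lies outside $\cR'$ and its coefficient exceeds $\lambda$. The cubes of eligible tiles have measure at most $\|f\|_1/\lambda$, so we can go through their generations from the largest down. Over each cube $I$, choose a maximal set of eligible tiles $(I,Q)$ whose phases have $\|\cdot\|_I$-distance at least $D_0$ from each other, and from the phases already chosen over ancestors of $I$. Such a set is countable. Let $\PP_m$ consist of all the chosen tiles.

By maximality, every eligible $P$ satisfies $\rho(P,P^*)\le1+D_0\le A$ for some $P^*\in\PP_m$. Hence $a\le\lambda$ outside $\cR_m$. It remains to prove \eqref{eq:count}.

\subsection*{Step 2: There are no collisions}
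We say that $P\in\PP_m$ is \emph{alive} on a dyadic cube $I\subseteq I_P$ if
\[
(I',Q_P)\notin\cR'\quad\text{and}\quad a(I',Q_P)\ge\kappa\lambda\qquad\text{for all dyadic }I'\text{ with }I\subseteq I'\subseteq I_P.
\]
Each $P$ is alive on $I_P$. If $P$ is alive on $I$, then $(I,Q_P)$ satisfies the hypotheses of Lemma \ref{lem:jump}, by \eqref{eq:far} and $\kappa\ge1/2$. We claim that
\begin{equation}\label{eq:sep}
\|Q_P-Q_{P'}\|_I\ge D_0\qquad\text{if }P\ne P'\text{ are both alive on }I.
\end{equation}

Suppose this fails. By the selection, the inequality does hold on the smaller of $I_P$ and $I_{P'}$. Let $I'\supsetneq I$ be the smallest dyadic cube containing $I$ on which it holds. Both tiles are alive on $I'$, and $D_0\le\|Q_P-Q_{P'}\|_{I'}\le D_1$ by \eqref{eq:poly}. Put $g=fe^{iQ_{P'}}$. Lemma \ref{lem:jump}, applied to $(I',Q_P)$, gives a cube $J\subsetneq I'$ with
\[
\ell(J)\ge D_1^{-4}\ell(I'),\qquad\|\Delta_Jg\|\ge\lambda/D_1.
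\]
On the other hand, $\|\av g_{I'}\|\ge\kappa\lambda$. By \eqref{eq:rho} and \eqref{eq:near}, applied at $(I',Q_{P'})$, we have $\|\av g_L\|\le\lambda/\kappa$ for all dyadic $L\subseteq I'$ with $\ell(L)\ge\ell(J)$. Use Lemma \ref{lem:energy} for the strict ancestors of $J$ inside $I'$. It gives
\[
c_0D_1^{-4n}(\lambda/D_1)^q\le(\kappa^{-q}-\kappa^q)\lambda^q,
\]
which contradicts \eqref{eq:kappa}.

\subsection*{Step 3: A fixed portion of each martingale survives}
Fix $P\in\PP_m$, and consider the maximal dyadic cubes $J\subset I_P$ on which $P$ is not alive. Let $Z_P$ be the complement of their union in $I_P$. Call such a cube \emph{faded} if $a(J,Q_P)<\kappa\lambda$, and an \emph{exit} of $P$ otherwise. At an exit, $P$ is alive on $\hat J$ and $(J,Q_P)\in\cR'$.

At every exit, $a(J,Q_P)\le\lambda/\kappa$, by \eqref{eq:near} applied at $(\hat J,Q_P)$. Also $\|f\|\le\lambda/\kappa$ almost everywhere on $Z_P$, by \eqref{eq:near} and Lebesgue differentiation. If the faded cubes occupy a fraction $t$ of $I_P$, it follows that
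\[
\lambda<a(P)\le t\kappa\lambda+(1-t)\lambda/\kappa.
\]
Thus $t\le1/(1+\kappa)\le2/3$.

The sets $Z_P$ are pairwise disjoint, by \eqref{eq:sep} and the fact that $\|Q\|_{I_k(x)}\to0$ as $k\to-\infty$. They lie in a union of dyadic cubes on which $\|f\|$ has average greater than $\lambda$. So their total measure is at most $\|f\|_1/\lambda$, and
\begin{equation}\label{eq:survive}
\frac13\sum_{P\in\PP_m}|I_P|\le\frac{\|f\|_1}\lambda+\sum_{P\in\PP_m}\ \sum_{J\text{ exit of }P}|J|.
\end{equation}

\subsection*{Step 4: Counting the exits}
Assign each pair $(P,J)$ in the last sum to an old top $P^*=(I^*,Q^*)\in\PP_j$, $j<m$, such that
\begin{equation}\label{eq:exit}
\rho\big((J,Q_P),P^*\big)\le K<\rho\big((\hat J,Q_P),P^*\big),\qquad K=A^{m-j+1}.
\end{equation}
We claim that, for each $P^*$,
\begin{equation}\label{eq:onetree}
\sum_{(P,J)\text{ assigned to }P^*}|J|\le K^C|I^*|.
\end{equation}
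In this step $C$ may change from line to line, but it depends only on $n,d,q,c_0$. Since $K\ge2$, constant factors are absorbed into $K^C$.

By \eqref{eq:exit} and \eqref{eq:poly}, $D:=\|Q_P-Q^*\|_{\hat J}\le(3K)^\beta$. For fixed $J$, the phases $Q_P$ that occur are $D_0$-separated in $\|\cdot\|_{\hat J}$, by \eqref{eq:sep}. Comparing volumes in the space of phases, we see that there are at most $K^C$ of them. It is therefore enough to sum $|J|$ over the distinct cubes $J$, and we keep one $P$ for each.

If $\hat J\not\subseteq KI^*$, then $J$ is a maximal dyadic subcube of $KI^*$. These cubes have total measure at most $K^n|I^*|$.

If $\hat J\subseteq KI^*$, then \eqref{eq:exit} forces $D>K^\beta-1\ge D_0$. Put $g^*=fe^{iQ^*}$. Lemma \ref{lem:jump}, applied to $(\hat J,Q_P)$, gives a cube $J'\subsetneq\hat J$ with
\[
\ell(J')\ge K^{-C}\ell(\hat J),\qquad\|\Delta_{J'}g^*\|\ge K^{-C}\lambda.
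\]
Let $L$ be a child of any strict ancestor of $J'$. Then $J'\subseteq3L$, and hence $\hat J\subseteq K^CL$. Together with the upper bound for $D$, this gives $\rho((\hat J,Q_P),(L,Q^*))\le K^C$. By \eqref{eq:far},
\[
\|\av{g^*}_L\|\le K^C\lambda.
\]
In each maximal dyadic subcube of $KI^*$, apply Lemma \ref{lem:energy} to the strict ancestors of all the cubes $J'$. Summing over distinct cubes $J'$, we get
\[
\sum_{J'}|J'|\le K^C|I^*|.
\]
Each $J'$ comes from at most $C\log K$ cubes $J$, and each of these has $|J|\le K^C|J'|$. This proves \eqref{eq:onetree}.

Finally, \eqref{eq:survive}, \eqref{eq:onetree} and the induction hypothesis yield
\[
\sum_{P\in\PP_m}|I_P|\le3\Big(2^m+\sum_{j=1}^{m-1}A^{2C(m-j)}B^j\Big)\|f\|_1\le B^m\|f\|_1,
\]
provided that $B\ge12A^{2C}$. This proves $\mathscr P(m)$, and with it Proposition \ref{prop:count}.\qed

\section{Estimates for the Carleson Operator: Theorems \ref{thm:main} and \ref{thm:poly}}\label{sec:carleson}

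Fix a smooth function $\phi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Let $T_k$ be the operator with kernel
\[
\cK_k(x,y)=\cK(x,y)\big(\phi(2^{-k}|x-y|)-\phi(2^{1-k}|x-y|)\big).
\]
As a function of $y$, this kernel vanishes outside $3I_k(x)$. It has size $O(2^{-kn})$ and H\"older seminorm $[\cK_k(x,\cdot)]_\theta\lesssim2^{-k(n+\theta)}$.

Sums of the $T_kg$ over intervals of scales agree with sharp truncations of $Tg$, up to errors $O(Mg)$. The maximal truncation of a Calder\'on--Zygmund operator with operator-valued kernel is bounded on every $L^s$, $1<s<\infty$ \cite{RRT}. Thus
\begin{equation}\label{eq:cotlar}
\Big\|\sup_{k_1\le k_2}\Big\|\sum_{k=k_1}^{k_2}T_kg\Big\|\,\Big\|_s\lesssim\|g\|_s,\qquad1<s<\infty.
\end{equation}

\subsection{Estimates for localized operators}

\begin{definition}
A bounded function $g$ is \emph{$\lambda$-small} at a dyadic cube $I$ if, for every integer $l\ge0$,
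\[
\sum_{\substack{J\subseteq3I\text{ dyadic}\\ \ell(J)=2^{-l}\ell(I)}}|J|\,\|\av g_J\|\le\lambda2^{\alpha l}|3I|.
\]
\end{definition}

Suppose that $g$ is $\lambda$-small at $I$, and that $J\subseteq3I$ is a dyadic cube of side $\ell(I)$ or $\ell(I)/2$. Since $\alpha<\theta$, identity \eqref{eq:haar} gives
\begin{equation}\label{eq:pair}
\|\av g_J\|\lesssim\lambda,\qquad\big\|\av{\chi\,(g-\av g_J)}_J\big\|\lesssim\sum_{l\ge1}[\chi]_\theta\big(2^{-l}\ell(J)\big)^\theta\lambda2^{\alpha l}\lesssim\lambda\,\ell(J)^\theta[\chi]_\theta,
\end{equation}
where the H\"older seminorm is taken on $J$. Put
\[
F_k(x,Q)=e^{-iQ(x)}T_k(fe^{iQ})(x).
\]

\begin{lemma}\label{lem:single}
If $fe^{iQ}$ is $\lambda$-small at $I=I_k(x)$, then $\|F_k(x,Q)\|\lesssim\lambda$. If in addition $\|Q-Q'\|_I\le1$, then
\[
\|F_k(x,Q)-F_k(x,Q')\|\lesssim\lambda\|Q-Q'\|_I.
\]
\end{lemma}

\begin{proof}
Use \eqref{eq:pair} on each of the $3^n$ dyadic cubes which make up $3I$. For the first bound take $\chi=\cK_k(x,\cdot)$. For the second, multiply this by $1-e^{i(Q'-Q)(y)-i(Q'-Q)(x)}$. By \eqref{eq:poly}, this factor is $O(\|Q-Q'\|_I)$ on $3I$, and its gradient is $O(2^{-k}\|Q-Q'\|_I)$.
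\end{proof}

For a cube $U$, define
\[
T_{\lambda,U}g(x)=\sup\Big\|\sum_{k=k_1}^{k_2}T_kg(x)\Big\|.
\]
The supremum is over those $k_1\le k_2$ for which $I_{k_2}(x)\subseteq U$ and $g$ is $\lambda$-small at $I_k(x)$ for all $k\ge k_1$. An empty supremum is $0$.

\begin{proposition}[Tree estimate]\label{prop:tree}
For $1<s<\infty$, we have $\|T_{\lambda,U}g\|_s\lesssim\lambda|U|^{1/s}$.
\end{proposition}

\begin{proof}
Splitting $U$ into its maximal dyadic subcubes, we may assume that $U$ is dyadic. By monotone convergence, we may also require $k_1\ge k_0$ for a fixed $k_0$.

Let $\cS$ consist of the dyadic cubes $I\subseteq U$ with $\ell(I)\ge2^{k_0}$ such that $g$ is $\lambda$-small at $I$ and at all its ancestors. We may assume that $\cS\neq\emptyset$. Let $\mathcal G$ consist of the dyadic cubes $J$ such that $J\subseteq3I$ and $\ell(J)=\ell(I)$ for some $I\in\cS$. This finite family contains the $3^n$ cubes which make up $3U$, and it contains the parent of each of its other members.

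Let $\mathcal J$ be the set of children of cubes of $\mathcal G$ which are not themselves in $\mathcal G$. It is a partition of $3U$. If $I\in\cS$, then $3I$ is a union of cubes of $\mathcal J$. Moreover, \eqref{eq:pair} holds on every $J\in\mathcal J$. In particular, the function
\[
h=\sum_{J\in\mathcal J}\av g_J\one_J
\]
satisfies $\|h\|\lesssim\lambda\one_{3U}$, and its contribution is controlled by \eqref{eq:cotlar}.

For $g-h$, the second estimate in \eqref{eq:pair} gives
\[
\sum_{k:\,I_k(x)\in\cS}\|T_k(g-h)(x)\|\lesssim\lambda\sum_{J\in\mathcal J}\ \sum_{k:\,J\subseteq3I_k(x)}\Big(\frac{\ell(J)}{2^k}\Big)^{n+\theta}\lesssim\lambda\sum_{J\in\mathcal J}\big(M\one_J(x)\big)^\gamma,
\]
where $\gamma=1+\theta/n$. By the Fefferman--Stein maximal inequality \cite{FS} in $L^{s\gamma}(\ell^\gamma)$, the last expression has $L^s$ norm $\lesssim\lambda|U|^{1/s}$.
\end{proof}

\subsection{Summing over the trees}
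Take the families $\PP_j$ of Proposition \ref{prop:count}. For $m\ge0$, let
\[
W_m(x,Q)=\{k\in\mathbb Z:\ (I_k(x),Q)\in\cR_{m+1}\setminus\cR_m\}.
\]
By \eqref{eq:rho} and \eqref{eq:submult}, a tile of $\cR_m$ stays in $\cR_m$ when its cube is replaced by a subcube. Therefore the $W_m(x,Q)$ are disjoint intervals of integers.

We have two sources of smallness. First, $fe^{iQ}$ is always $Mf(x)$-small at $I_k(x)$. Second,
\begin{equation}\label{eq:small}
\begin{gathered}
\text{if }(I,Q)\notin\cR_m\text{ and }\|Q-Q'\|_I\le1,\\
\text{then }fe^{iQ'}\text{ is }12\kappa^m\text{-small at every dyadic }I'\supseteq I.
\end{gathered}
\end{equation}
Indeed, if $J\subseteq3I'$ and $\ell(J)=2^{-l}\ell(I')$, then $\rho((I,Q),(J,Q'))\le6\cdot2^l$, and \eqref{eq:outside} applies. In particular, Lemma \ref{lem:single} shows that $F_k(x,Q)=0$ if $k$ belongs to none of the $W_m(x,Q)$.

\begin{proposition}\label{prop:level}
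There are functions $\Gamma_m\ge\min(\kappa^m,Mf)$ such that
\[
\Big\|\sum_{k=k_1}^{k_2}F_k(x,Q)\Big\|\lesssim\Gamma_m(x)\qquad\text{whenever }k_1,k_2\in W_m(x,Q),
\]
and such that $\|\Gamma_m\|_p\lesssim\kappa^{m/(2p')}\|f\|_1^{1/p}$ for every $1<p<\infty$.
\end{proposition}

\begin{proof}
The sets $\Omega_l=\{\kappa^{l+1}<Mf\le\kappa^l\}$, $l\ge0$, partition $\R^n$, and $|\Omega_l|\lesssim\kappa^{-l}\|f\|_1$. For $x\in\Omega_l$, put $\mu=\max(l,m)$, $\lambda=12\kappa^\mu$, and
\[
\Gamma_m(x)=(m+1)\lambda+\sup_{(I^*,Q^*)\in\PP_1\cup\dots\cup\PP_{m+1}}T_{\lambda,A^{m+1}I^*}(fe^{iQ^*})(x).
\]

Let $k_1\le k_2$ lie in $W_m(x,Q)$. Then $fe^{iQ}$ is $\lambda$-small at $I_k(x)$ for every $k\ge k_1$. Since $(I_{k_2}(x),Q)\in\cR_{m+1}$, one of the tops in the supremum satisfies
\[
I_{k_2}(x)\subseteq A^{m+1}I^*,\qquad\|Q-Q^*\|_{I_{k_2}(x)}\le A^{\beta(m+1)}.
\]
Let $k_3\le k_2$ be the largest integer with $\|Q-Q^*\|_{I_{k_3}(x)}\le1$. By \eqref{eq:poly}, $k_2-k_3\lesssim m+1$. So, by Lemma \ref{lem:single}, the terms with $k>k_3$ contribute $O((m+1)\lambda)$.

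If $k_1\le k_3$, we replace $Q$ by $Q^*$ in the other terms. By the same lemma, the error is $\lesssim\lambda\sum_{k\le k_3}2^{k-k_3}\lesssim\lambda$. The two sources of smallness, with $I=I_{k_1}(x)$ in \eqref{eq:small}, show that $fe^{iQ^*}$ is also $\lambda$-small at $I_k(x)$ for all $k\ge k_1$. Hence the resulting sum has norm at most $T_{\lambda,A^{m+1}I^*}(fe^{iQ^*})(x)$. This proves the pointwise bound.

For $s>p$, we bound the supremum over tops by an $\ell^s$ sum. Proposition \ref{prop:tree} and \eqref{eq:count} give
\[
\|\Gamma_m\|_{L^s(\Omega_l)}\lesssim\kappa^\mu\Big((m+1)|\Omega_l|^{1/s}+\big((A^nB)^m\|f\|_1\big)^{1/s}\Big).
\]
By H\"older's inequality and $|\Omega_l|\lesssim\kappa^{-\mu}\|f\|_1$,
\[
\|\Gamma_m\|_{L^p(\Omega_l)}\lesssim(\mu+1)\kappa^{\mu/p'}(A^nB)^{\mu/s}\|f\|_1^{1/p}.
\]
Choose $s$ so large that $(A^nB)^{1/s}\le\kappa^{-1/(4p')}$, and sum over $l$.
\end{proof}

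\subsection{Proof of Theorem \ref{thm:poly}}\label{subsec:interp}
We have shown that $\mathcal C_df\lesssim Mf+\sum_m\Gamma_m$. Therefore
\begin{equation}\label{eq:restricted}
\|\mathcal C_df\|_p\lesssim\|f\|_1^{1/p},\qquad1<p<\infty,
\end{equation}
for all compactly supported $f$ with $\|f\|_\infty\le1$.

Now write a compactly supported simple function as $f=\|f(\cdot)\|\,v$, where $v$ has compact support and $\|v\|_\infty\le1$. By \eqref{eq:restricted}, the sublinear operator $\varphi\mapsto\mathcal C_d(\varphi v)$, acting on scalar functions, has restricted type $(p,p)$ for every $1<p<\infty$, uniformly in $v$. The Marcinkiewicz theorem gives the strong type. Each truncated integral is continuous in $f\in L^p(\R^n;X)$, so the general case follows by density and Fatou's lemma.

For the last assertion of the theorem, recall that a scalar Calder\'on--Zygmund operator is bounded on $L^2(\R^n;X)$ when $X$ is UMD \cite{Fig}.\qed

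\subsection{Proof of Theorem \ref{thm:main}}
Let $X$ be UMD. For $|t|\le1/2$, the Dirichlet kernel equals $\sin((2N+1)\pi t)/(\pi t)+O(1)$, uniformly in $N$. With $\cK(x,y)=1/(x-y)$ and $f$ extended periodically, it follows that
\[
\sup_N\|S_Nf(x)\|\lesssim\mathcal C_1(f\one_{[-1,1]})(x)+\|f\|_{L^1(\T;X)},\qquad|x|\le1/2.
\]
Theorem \ref{thm:poly} gives \eqref{eq:CH}. Almost everywhere convergence follows, because trigonometric polynomials are dense in $L^p(\T;X)$.

Conversely, \eqref{eq:CH} makes the operators $S_N$ uniformly bounded on $L^p(\T;X)$. Then the Riesz projection is bounded, and $X$ is UMD by \cite{Bou83}.\qed

\section{Variation Norm Estimates: Theorem \ref{thm:var}}\label{sec:var}

Let $X$ be UMD, and write $\|\cdot\|_{V^r}$ for the $r$-variation seminorm. We use a result without modulations, due to Hong and Ma \cite{HM} and to Hong, Liu and Ma \cite{HLM}. Put
\[
\mathcal H_\tau g(x)=\mathrm{p.v.}\int_{|t|<\tau}g(x-t)\frac{dt}t,\qquad\mathcal A_\tau g(x)=\frac1{2\tau}\int_{|t|<\tau}g(x-t)\,dt.
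\]
If $X$ is UMD and has martingale cotype $q$, as it does by \eqref{eq:convex}, then for every $u>q$ the operator
\[
\mathcal Wg(x)=\|\mathcal H_\tau g(x)\|_{V^u(\tau>0)}+\|\mathcal A_\tau g(x)\|_{V^u(\tau>0)}
\]
is bounded from $L^2(\R;X)$ to $L^2(\R)$. Fix such a $u<\infty$.

We apply the previous sections with $n=d=\beta=1$, $\cK(x,y)=1/(x-y)$ and the phases $Q_\xi(y)=-\xi y$. Again $f$ has compact support and $0<\|f\|_\infty\le1$. For almost every $x$, the integral
\[
\Phi(x,\xi)=\mathrm{p.v.}\int f(x-t)e^{i\xi t}\frac{dt}t=\sum_kF_k(x,Q_\xi)
\]
exists at $\xi=0$, and hence for all $\xi$. We have $2\pi\mathcal V_rf(x)=\|\Phi(x,\cdot)\|_{V^r}$.

\subsection{Approximation at level $m$}
Consider a top $(I^*,Q_{\xi^*})\in\PP_j$, $j\le m$, with its aperture $K=A^{m-j+1}$. Call it \emph{active} at $x$ if $KI^*$ contains a dyadic interval containing $x$, and let $h$ be the largest length of such an interval. By \eqref{eq:count}, the number $\nu(x)$ of active tops is finite almost everywhere. Define
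\[
R(x,\xi)=\max_{\text{active tops}}\min\Big(h,\frac{K-1}{|\xi-\xi^*|}\Big),\qquad
\Phi_m(x,\xi)=\mathrm{p.v.}\int f(x-t)e^{i\xi t}\phi\Big(\frac{|t|}{R(x,\xi)}\Big)\frac{dt}t.
\]
Both are taken to be $0$ if there is no active top. In particular, $\Phi_0=0$.

By the definition of a tree, $(I_k(x),Q_\xi)\in\cR_m$ if and only if $2^k\le R(x,\xi)$. Thus $\Phi-\Phi_m$ is the sum of the $F_k(x,Q_\xi)$ over the scales outside $\cR_m$, plus at most one boundary term. The kernel of the boundary term obeys the same estimates as $\cK_k$, where $k$ is the smallest scale outside $\cR_m$. By the proof of Lemma \ref{lem:single}, this term is $O(\min(\kappa^m,Mf(x)))$. Proposition \ref{prop:level} now gives
\begin{equation}\label{eq:error}
\sup_\xi\|\Phi(x,\xi)-\Phi_m(x,\xi)\|\lesssim E_m(x):=\sum_{j\ge m}\Gamma_j(x),\qquad\|E_m\|_p\lesssim\kappa^{m/(2p')}\|f\|_1^{1/p},
\end{equation}
for all $1<p<\infty$.

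\subsection{The variation of the approximation}
The function $1/R(x,\cdot)$ is the minimum of $\nu(x)$ functions, each with three affine pieces. So we can cut $\R$ into $O(\nu(x)^2)$ closed intervals, on each of which one of the following two cases holds for a single active top.

In the first case, $R=h$ and $|\xi-\xi^*|\le K/h$. Then $\|\partial_\xi\Phi_m\|\le2h$, and the variation on the interval is at most $4K$.

In the second case, $R=(K-1)/|\eta|$, where $\eta=\xi-\xi^*$ has constant sign. Put
\[
g^*(y)=f(y)e^{-i\xi^*y}\one_{3KI^*}(y),\qquad w_1(s)=\phi\Big(\frac s{K-1}\Big)\cos s,\qquad w_2(s)=\phi\Big(\frac s{K-1}\Big)\frac{\sin s}s.
\]
The cutoff in $g^*$ has no effect on the integral, since $R\le h\le K|I^*|$. Writing $w_j(s)=-\int_s^\infty w_j'$, we find
\[
e^{-i\xi^*x}\Phi_m(x,\xi)=-\int_0^\infty\Big(w_1'(s)\,\mathcal H_{s/|\eta|}g^*(x)+2i\operatorname{sgn}(\eta)\,s\,w_2'(s)\,\mathcal A_{s/|\eta|}g^*(x)\Big)ds.
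\]
As $\int_0^\infty(|w_1'|+s|w_2'|)\,ds\lesssim K$, the $u$-variation on the interval is $O(K\,\mathcal Wg^*(x))$.

Adding the intervals, we obtain
\[
U_m(x):=\|\Phi_m(x,\cdot)\|_{V^u}\lesssim A^m\Big(\sum_{\PP_1\cup\dots\cup\PP_m}\one_{KI^*}(x)\big(1+\mathcal Wg^*(x)\big)\Big)^3.
\]
Each summand has integral $O(K|I^*|)$, by the $L^2$ bound for $\mathcal W$. By \eqref{eq:count}, there is a constant $B_1$ such that
\begin{equation}\label{eq:Um}
\int_\R U_m^{1/3}\lesssim B_1^m\|f\|_1.
\end{equation}

\subsection{Proof of Theorem \ref{thm:var}}
Let $r=u/\varepsilon$, where $0<\varepsilon<1/(3p)$. By \eqref{eq:error}, for almost every $x$ we have $\Phi=\sum_m(\Phi_{m+1}-\Phi_m)$ uniformly in $\xi$. Hence
\[
\mathcal V_rf\lesssim\sum_{m\ge0}E_m^{1-\varepsilon}(U_m+U_{m+1})^\varepsilon.
\]
Define $p_1\in[p,\infty)$ by $1/p=(1-\varepsilon)/p_1+3\varepsilon$. By H\"older's inequality, \eqref{eq:error} with exponent $p_1$, and \eqref{eq:Um},
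\[
\|\mathcal V_rf\|_p\lesssim\sum_{m\ge0}\big(\kappa^{(1-\varepsilon)/(2p')}B_1^{3\varepsilon}\big)^m\|f\|_1^{1/p}.
\]
The series converges if $r$ is large enough. We use this estimate at two exponents, one on each side of the given $p$, with a common large $r$. Then we interpolate as in Section \ref{subsec:interp}.\qed

\section{The Rubio de Francia Square Function: Theorem \ref{thm:RF}}\label{sec:RF}

We construct functions with a common modulus whose square functions are large on prescribed disjoint sets. The starting point is that a function supported on half of the circle can have any finite set of Fourier coefficients, up to a small factor. A long product compensates for that factor.

\subsection{The construction}
Let $J=[0,1/2)\subset\T$, and let $E_1,\dots,E_N$ be disjoint nondegenerate intervals in $[1/2,1)$. For an integer $n\ge1$ and an even integer $R\ge2$, put
\begin{align*}
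F&=\{t\in\T:\ R^jt\in J\text{ for }0\le j<n\},\\
\Omega_\nu&=\bigcup_{k=0}^{n-1}\{t\in\T:\ R^jt\in J\text{ for }0\le j<k,\ R^kt\in E_\nu\}.
\end{align*}
Then $|F|=2^{-n}$, and the sets in these unions are disjoint as $k$ and $\nu$ vary.

\begin{proposition}\label{prop:example}
There are $n$, $R$, a finite family of disjoint intervals of integers, and functions $f_1,\dots,f_N$ on $\T$ such that
\[
|f_\nu|=2^{n/2}\one_F,\qquad\int_{\Omega_\nu}RF(f_\nu)^2\ge\frac15\qquad(1\le\nu\le N).
\]
\end{proposition}

\begin{proof}
Choose nonzero real trigonometric polynomials $\psi_\nu$, with spectra in a common interval $\Sigma=[-L,L]$, such that $\int_{E_\nu}\psi_\nu^2\ge\frac12\|\psi_\nu\|_2^2$. The map $v\mapsto S_\Sigma(\one_Jv)$ is positive definite on the real trigonometric polynomials of degree at most $L$. Hence $\psi_\nu=S_\Sigma(\one_Jv_\nu)$ for such a polynomial $v_\nu$. Take $\varepsilon>0$ with $\varepsilon|v_\nu|\le1$ for all $\nu$, and set
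\[
u_\nu(t)=\one_J(t)\Big(\varepsilon v_\nu(t)+i\sqrt{2-\varepsilon^2v_\nu(t)^2}\,\operatorname{sgn}\sin(2\pi bt)\Big).
\]
Then $|u_\nu|=\sqrt2\,\one_J$, and $S_\Sigma u_\nu\to\varepsilon\psi_\nu$ as the integer $b$ tends to infinity. For $b$ large,
\[
\eta_\nu:=\|S_\Sigma u_\nu\|_2^2\in(0,1],\qquad\int_{E_\nu}|S_\Sigma u_\nu|^2\ge\eta_\nu/3.
\]
Choose $n$ such that $(1-\eta_\nu)^n\le1/4$ for all $\nu$, and let $f_\nu(t)=\prod_{j<n}u_\nu(R^jt)$.

For $L'>L$ and $R>2L'$, define $\tilde f_\nu$ in the same way from $\tilde u_\nu=S_{[-L',L']}u_\nu$. The integers $\sum_{j<n}m_jR^j$ with $|m_j|\le L'$ are ordered lexicographically by their digits, starting from the highest. For each $k<n$ and each choice of digits $m_{k+1},\dots,m_{n-1}\notin\Sigma$, take the smallest interval containing all these integers with the given high digits and with $m_k\in\Sigma$. These intervals are disjoint, and for this family
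\[
RF(\tilde f_\nu)(t)^2=\sum_{k<n}\big(\|\tilde u_\nu\|_2^2-\eta_\nu\big)^{n-1-k}\,|S_\Sigma u_\nu(R^kt)|^2\prod_{j<k}|\tilde u_\nu(R^jt)|^2.
\]

For bounded functions $\varphi_j$, we have $\int\prod_j\varphi_j(R^jt)\,dt\to\prod_j\int\varphi_j$ as $R\to\infty$, as one sees by approximating with Fej\'er means. Let $R\to\infty$, and then $L'\to\infty$. In this limit $\|f_\nu-\tilde f_\nu\|_2\to0$. Integrating the $k$th term above over the $k$th part of $\Omega_\nu$, we see that $\int_{\Omega_\nu}RF(\tilde f_\nu)^2$ has lower limit at least
\[
\frac{\eta_\nu}3\sum_{k<n}(1-\eta_\nu)^{n-1-k}\ge\frac14.
\]
Since $RF$ is sublinear and has norm at most $1$ on $L^2$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:RF}}

i) Hilbert spaces have $\mathrm{LPR}_2$ by Plancherel's theorem. Suppose that $X$ has $\mathrm{LPR}_2$, and let $x_1,\dots,x_N\in X$. Apply the inequality to $f=\sum_\nu\epsilon'_\nu f_\nu x_\nu$, where the $\epsilon'_\nu$ are new independent signs. For $t\in\Omega_\nu$, averaging over the signs $\epsilon'_{\nu'}$ with $\nu'\ne\nu$ shows that
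\[
\E\E'\Big\|\sum_I\epsilon_IS_If(t)\Big\|^2\ge RF(f_\nu)(t)^2\|x_\nu\|^2.
\]
By Proposition \ref{prop:example} and the contraction principle,
\[
\frac15\sum_\nu\|x_\nu\|^2\le C\,\E'\|f\|_{L^2(\T;X)}^2\le4C\,\E'\Big\|\sum_\nu\epsilon'_\nu x_\nu\Big\|^2.
\]
Thus $X$ has cotype $2$. It also has type $2$ \cite{HTY}, so it is isomorphic to a Hilbert space by Kwapie\'n's theorem \cite{Kwa}.

ii) Let $X=L^2(\T;\ell^4)$. For $f\in X$, consider the $X$-valued function $G(t)=f(t+\cdot)$. For almost every $t$,
\[
\|G(t)\|_X=\|f\|_X,\qquad\Big\|\sum_I\epsilon_IS_IG(t)\Big\|_X=\Big\|\sum_I\epsilon_IS_If\Big\|_X.
\]
So $\mathrm{LPR}_p$ for $X$ would imply $\mathrm{LPR}_2$ for $\ell^4$, contradicting i).

iii) Use Proposition \ref{prop:example} with $N=1$ and $E_1=[3/4,3/4+\delta]$, where $\delta\le1/8$. Extend everything periodically to $\R$. Replacing $E_1$ by $[1/2,1)$ in the definition of $\Omega_1$ places each of its intervals $E$ inside an interval $H$, with
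\[
|E|=2\delta|H|,\qquad\operatorname{dist}(E,H^c)\ge|H|/4.
\]
The intervals $H$ are disjoint from each other and from $F$. An interval which meets both $F$ and $E$ therefore contains at least a quarter of $H$. It follows that $M\one_{\Omega_1}\le8\delta$ on $F$.

Fix a Schwartz function $\varphi$ with frequencies in $[-1,1]$ and with $|\varphi|\ge1$ on $[0,1]$. Replace each interval of integers $I=[m_1,m_2]$ by $\tilde I=[2\pi m_1-2,2\pi m_2+2]$. These intervals are disjoint, and $S_{\tilde I}(\varphi f_1)=\varphi S_If_1$. Taking $\delta$ small, we obtain for each $j\ge1$ a function $g_j=\varphi f_1$, a bounded set $O_j=\Omega_1\cap[0,1]$, and a finite family of intervals, such that
\[
\int_{O_j}RF(g_j)^2\ge\frac15,\qquad\int_\R|g_j|^2(M\one_{O_j})^{1/2}\le2^{-j}.
\]

Modulate the $g_j$, and shift their families accordingly, so that all the intervals form one disjoint family. Then translate the pairs $(g_j,O_j)$ so far apart that $\int|g_j|^2(M\one_{O_l})^{1/2}\le2^{-j-l}$ for $l\ne j$. This is possible because each $M\one_{O_l}$ is bounded and vanishes at infinity. The weight $w=(M\one_{\bigcup_lO_l})^{1/2}$ belongs to $A_1$ by the Coifman--Rochberg theorem \cite{CR}. For every $j$,
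\[
\int_\R RF(g_j)^2w\ge\frac15,\qquad\int_\R|g_j|^2w\le2^{1-j}.
\]
Hence $RF$ is unbounded on $L^2(w)$.\qed

\begin{thebibliography}{99}

\bibitem{AU} A. Amenta and G. Uraltsev, \emph{Variational Carleson operators in UMD spaces}, arXiv preprint, 2020.

\bibitem{BM} C. Benea and C. Muscalu, \emph{Multiple vector-valued inequalities via the helicoidal method}, Anal. PDE 9 (2016).

\bibitem{Bou82} J. Bourgain, \emph{A Hausdorff--Young inequality for B-convex Banach spaces}, Pacific J. Math. 101 (1982).

\bibitem{Bou83} J. Bourgain, \emph{Some remarks on Banach spaces in which martingale difference sequences are unconditional}, Ark. Mat. 21 (1983).

\bibitem{Bur} D. L. Burkholder, \emph{A geometric condition that implies the existence of certain singular integrals of Banach-space-valued functions}, Conference on Harmonic Analysis in Honor of Antoni Zygmund, Wadsworth, 1983.

\bibitem{Car} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966).

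\bibitem{CR} R. R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980).

\bibitem{DFPR} F. Di Plinio, M. Fl\'orez-Amatriain, I. Parissis and L. Roncal, \emph{Pointwise localization and sharp weighted bounds for Rubio de Francia square functions}, arXiv preprint, 2023.

\bibitem{DT} Y. Do and C. Thiele, \emph{$L^p$ theory for outer measures and two themes of Lennart Carleson united}, Bull. Amer. Math. Soc. 52 (2015).

\bibitem{Fef} C. Fefferman, \emph{Pointwise convergence of Fourier series}, Ann. of Math. 98 (1973).

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{Some maximal inequalities}, Amer. J. Math. 93 (1971).

\bibitem{Fig} T. Figiel, \emph{Singular integral operators: a martingale approach}, Geometry of Banach Spaces, London Math. Soc. Lecture Note Ser. 158, 1990.

\bibitem{HLM} G. Hong, W. Liu and T. Ma, \emph{Vector-valued $q$-variational inequalities for averaging operators and the Hilbert transform}, Arch. Math. 115 (2020).

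\bibitem{HM} G. Hong and T. Ma, \emph{Vector valued $q$-variation for differential operators and semigroups I}, Math. Z. 286 (2017).

\bibitem{Hunt} R. A. Hunt, \emph{On the convergence of Fourier series}, Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968.

\bibitem{HL} T. Hyt\"onen and M. Lacey, \emph{Pointwise convergence of vector-valued Fourier series}, Math. Ann. 357 (2013).

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis, \emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

\bibitem{HTY} T. Hyt\"onen, J. L. Torrea and D. Yakubovich, \emph{The Littlewood--Paley--Rubio de Francia property of a Banach space for the case of equal intervals}, Proc. Roy. Soc. Edinburgh Sect. A 139 (2009).

\bibitem{Jam} R. C. James, \emph{Super-reflexive spaces with bases}, Pacific J. Math. 41 (1972).

\bibitem{Kwa} S. Kwapie\'n, \emph{Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients}, Studia Math. 44 (1972).

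\bibitem{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. 7 (2000).

\bibitem{Lie} V. Lie, \emph{The polynomial Carleson operator}, Ann. of Math. 192 (2020).

\bibitem{LvN} E. Lorist and J. van Neerven, \emph{The bounds $\hbar_{p,X}\lesssim(\beta_{p,X})^2$ and $\beta_{p,X}\lesssim(\hbar_{p,X})^2$ are sharp}, arXiv:2609.10444.

\bibitem{OSTTW} R. Oberlin, A. Seeger, T. Tao, C. Thiele and J. Wright, \emph{A variation norm Carleson theorem}, J. Eur. Math. Soc. 14 (2012).

\bibitem{PSoX} J. Parcet, F. Soria and Q. Xu, \emph{On the growth of vector-valued Fourier series}, arXiv preprint, 2011.

\bibitem{Pis} G. Pisier, \emph{Martingales with values in uniformly convex spaces}, Israel J. Math. 20 (1975).

\bibitem{PSuX} D. Potapov, F. Sukochev and Q. Xu, \emph{On the vector-valued Littlewood--Paley--Rubio de Francia inequality}, Rev. Mat. Iberoam. 28 (2012).

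\bibitem{RF85} J. L. Rubio de Francia, \emph{A Littlewood--Paley inequality for arbitrary intervals}, Rev. Mat. Iberoamericana 1 (1985).

\bibitem{RF86} J. L. Rubio de Francia, \emph{Martingale and integral transforms of Banach space valued functions}, Probability and Banach Spaces, Lecture Notes in Math. 1221, Springer, 1986.

\bibitem{RRT} J. L. Rubio de Francia, F. J. Ruiz and J. L. Torrea, \emph{Calder\'on--Zygmund theory for operator-valued kernels}, Adv. Math. 62 (1986).

\bibitem{SW} E. M. Stein and S. Wainger, \emph{Oscillatory integrals related to Carleson's theorem}, Math. Res. Lett. 8 (2001).

\bibitem{ZK} P. Zorin-Kranich, \emph{Maximal polynomial modulations of singular integrals}, Adv. Math. 386 (2021).

\end{thebibliography}

\end{document}
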